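\documentclass{amsart}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{namedtheorem}{Theorem}
\renewcommand{\thenamedtheorem}{\Alph{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\uA}{\underline A}
\newcommand{\uN}{\underline N}
\newcommand{\uT}{\underline T}
\newcommand{\uF}{\underline{\mathbb F}_2}
\newcommand{\upi}{\underline\pi}
\newcommand{\fN}{\mathfrak N}
\newcommand{\tE}{\tilde E\mathcal P}
\newcommand{\iso}{\cong}
\newcommand{\smsh}{\wedge}
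\newcommand{\sym}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\infl}{infl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Equivariant characteristic numbers and bordism]
{Equivariant ordinary characteristic numbers determine unoriented bordism for every finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every finite group $G$, a closed smooth $G$-manifold bounds if and only if its characteristic numbers in equivariant ordinary cohomology, with the extended grading of Costenoble and Waner, vanish. We also show that every invariant mod $2$ cycle in a $G$-complex is homologous, through an invariant chain, to the image of a closed smooth $G$-manifold. Both results follow from a splitting of the geometric bordism spectrum. For complex manifolds, we show that the characteristic numbers of Costenoble and Hudson determine the bordism class when $G$ is abelian, but not for all finite groups.
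\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nonequivariantly, the link between manifolds and mod $2$ homology rests on two theorems of Thom \cite{Thom}. A closed manifold bounds exactly when its Stiefel--Whitney numbers vanish, and every mod $2$ homology class is carried by a closed manifold, which answers a question of Steenrod. Both follow from the existence of a section of the Thom class
\begin{equation}\label{eqn:classical}
 MO\to H\F .
\end{equation}

When a finite group $G$ acts, one first has to decide where the characteristic classes should live. Costenoble and Hudson \cite{CH} argue for the equivariant ordinary cohomology of \cite{CW}, whose grading is large enough to contain the dimension of every $G$-vector bundle. They calculate the cohomology of $B_{C_2}U(2)$, define characteristic numbers, and check that these distinguish the bordism classes of two complex lines and of two complex surfaces. This raises the question of whether such numbers are a complete invariant. We show that, for unoriented manifolds, they are, for all finite groups and in all dimensions.

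To state the result, let $\omega$ be the tautological bundle over the classifying space $B_GO(n+1)$ for real $G$-vector bundles of rank $n+1$. If $M$ is a closed smooth $G$-manifold of dimension $n$, let $\tau_M\colon M\to B_GO(n+1)$ classify $TM\oplus\R$. For a Mackey functor $\uT$, each class $c\in H_G^{\omega-1}(B_GO(n+1)_+;\uT)$ gives a characteristic number
\[
 c[M]=\sym{\tau_M^*c,[M]}\in\uT(G/G).
\]
Write $\uA$ for the Burnside ring Mackey functor and $\fN^G_*$ for geometric unoriented $G$-bordism, with no restriction on isotropy. Let $\uN$ be the quotient of $\uA$ with $\uN(G/K)=\fN^K_0$, and let $\uN^*=\Hom(\uN,\F)$ be its dual. These are described explicitly in \S\ref{sec:coefficients}. For a $2$-group, $\uN$ is the constant Mackey functor $\uF$, and the characteristic numbers with coefficients in $\uN^*$ are elements of $\F$.

\begin{namedtheorem}\label{thm:A}
Let $G$ be a finite group and $M$ a closed smooth $G$-manifold of dimension $n$. The following are equivalent.
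\begin{enumerate}
\item $M$ is the boundary of a compact smooth $G$-manifold.
\item $(\tau_M)_*[M]=0$ in $H^G_{\omega-1}(B_GO(n+1)_+;\uA)$.
\item $c[M]=0$ for every $c\in H_G^{\omega-1}(B_GO(n+1)_+;\uN^*)$.
\end{enumerate}
\end{namedtheorem}

The same holds for singular manifolds in any $G$-complex. We deduce this from the following analogue of the splitting of (\ref{eqn:classical}), which also solves the equivariant Steenrod problem mod $2$. Here $mO$ is the $G$-spectrum representing $\fN^G_*$.

\begin{namedtheorem}\label{thm:B}
For every finite group $G$, the Thom class $\mu\colon mO\to H\uN$ has a section in the homotopy category of genuine $G$-spectra. Consequently, for every $G$-CW complex $X$, every element of
\[
 H_n^G(X_+;\uF)=H_n\big(C_*(X;\F)^G\big)
\]
has the form $f_*[M]$ for a closed smooth $G$-manifold $M$ and a $G$-map $f\colon M\to X$.
\end{namedtheorem}

For complex manifolds, the setting of \cite{CH}, the answer depends on the group. Recall that the Bogomolov multiplier $B_0(G)$ is the quotient of $H_2(G;\Z)$ by the classes of tori mapping to $BG$. There are $p$-groups with $B_0(G)\neq0$ for every prime $p$ \cite{Bog}.

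\begin{namedtheorem}\label{thm:C}
Consider closed complex $G$-manifolds of a fixed dimension, with the characteristic numbers defined in \cite{CH}.
\begin{enumerate}
\item If $G$ is finite abelian, two such manifolds with the same characteristic numbers have the same class in unitary $G$-bordism.
\item If $G$ is a $3$-group with $B_0(G)\ne0$, there are two smooth projective varieties of the same dimension, with free $G$-actions, that have the same characteristic numbers in all gradings and with all coefficients, but are not bordant even as oriented $G$-manifolds.
\end{enumerate}
\end{namedtheorem}

The first part of Theorem~\ref{thm:C} is a fairly direct consequence of the known absence of torsion in the bordism ring. Theorem~\ref{thm:A} is of a different nature. Unoriented bordism is all torsion, and already for $C_4$ it is not detected by the bordism classes of the fixed sets and their normal bundles (Remark~\ref{rem:C4}).

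Let us compare these results with earlier work. The most studied characteristic numbers are those in Borel cohomology. Tom Dieck \cite{tD} proved that they determine unoriented bordism for $G=(\Z/2)^k$, and Bix and tom Dieck \cite{BtD} showed that there are no other such finite groups. Other kinds of numbers have been proposed, for example by Lee and Wasserman \cite{LW}. Stong \cite{Stong76} examined two kinds for $C_4$ and found that neither suffices. As far as we know, no theory of characteristic numbers had been shown to work for all finite groups.

One might try to follow Thom and write $mO$ as a wedge of Eilenberg--Mac\,Lane spectra. Costenoble \cite{Co} determined the homotopy type of $mO$ for $G=C_2$ and proved that this is impossible. Theorem~\ref{thm:B} says that the bottom Eilenberg--Mac\,Lane spectrum nevertheless always splits off, and this is enough for both of Thom's conclusions. A related result for cyclic $2$-groups is the construction by Hahn and Wilson \cite{HW} of $H\uF$ as a Thom spectrum.

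Our method is to approximate $H\uN$ by spectra that come with a map to $mO$. They are Steinberg summands of Thom spectra over $B_G(\Z/2)^n$. For the trivial group these summands were studied by Takayasu \cite{Tak}, following Mitchell and Priddy \cite{MP}, and the idea of using them to split (\ref{eqn:classical}) is due to Kashiwabara and Zare \cite{KZ}. Equivariant Steinberg summands appear in the work of Sankar \cite{Sankar}, who identified them with the layers of a filtration of $H\underline{\mathbb F}_p$ for $p$-groups; our count in \S\ref{sec:size} parallels his analysis of their fixed points. We do not need any filtration, or any knowledge of the equivariant Steenrod algebra. Instead we show that one explicit cohomology class generates a quotient of the Steinberg module, and compare dimensions with a calculation of Holler and Kriz \cite{HK}.

We do not calculate the cohomology of $B_GO(n)$, and we do not claim that the section in Theorem~\ref{thm:B} is multiplicative. We also leave open whether $mO$, which we show to be a retract of an $H\uN$-module, is itself such a module.

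The paper is organized as follows. In \S\ref{sec:coefficients} we describe $\uN$ and the geometric fixed points of $H\uN$. In \S\ref{sec:summand} we construct the approximating spectra, and in \S\ref{sec:size} we calculate their size. The splitting is proved in \S\ref{sec:splitting}, and Theorem~\ref{thm:A}, restated as Theorem~\ref{thm:numbers}, in \S\ref{sec:unoriented}. Theorem~\ref{thm:C} is proved in \S\ref{sec:complex}, which is independent of the rest. Appendix~\ref{app:background} collects the background on $G$-spectra, the extended grading and $mO$, and Appendix~\ref{app:steinberg} the algebra of the Steinberg module. Throughout, $G$ is a finite group, and $H_*$ and $H^*$ without further decoration denote nonequivariant homology and cohomology with coefficients in $\F$.

\section{The coefficients and their fixed points}\label{sec:coefficients}

Call a finite group \emph{$2$-perfect} if it has no subgroup of index $2$. For a finite group $L$, the smallest normal subgroup $O^2(L)$ whose quotient is a $2$-group is $2$-perfect, and it contains every $2$-perfect subgroup of $L$. For a finite $G$-set $T$ we have $\uN(T)=\fN_0^G(T)$. The following description of this group is essentially that of Stong \cite{Stong70}.

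\begin{proposition}\label{prop:N}
Sending a finite $G$-set $f\colon Z\to T$ to the sums $\sum_{z\in Z^P}f(z)$ defines an isomorphism
\[
 \uN(T)\iso\bigoplus_{(P)}\F[T^P]^{N_GP},
\]
where $P$ runs over the conjugacy classes of $2$-perfect subgroups of $G$. It is compatible with pushforward, pullback and products. The summand with $P=1$ is the constant Mackey functor $\uF$.
\end{proposition}

\begin{proof}
A $2$-perfect group has no nontrivial real representation of dimension one, so its fixed set in a compact $1$-manifold is a union of components. The map is therefore well defined, and the compatibilities are clear. For $T=G/K$, each side is the corresponding group for $K$ acting on a point, so we may assume that $T$ is a point.

For each $P$, choose $L_P$ so that $L_P/P$ is a Sylow $2$-subgroup of $N_GP/P$. Let $L$ be a subgroup with $O^2(L)=P$. If $L$ is not conjugate to $L_P$, then it has index $2$ in some subgroup $L'$, and $G/L$ bounds $G\times_{L'}[-1,1]$. Hence the orbits $G/L_P$ span the $\F$-vector space $\fN_0^G$. For $P'$ $2$-perfect, $(G/L_P)^{P'}$ is empty unless $P'$ is subconjugate to $P$, while $(G/L_P)^P=N_GP/L_P$ has odd cardinality. So the images of the $G/L_P$ form a unitriangular matrix.
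\end{proof}

It follows that the cellular chains of a $G$-CW complex $X$ are
\begin{equation}\label{eqn:chains}
 C_*^G(X;\uN)\iso\bigoplus_{(P)}C_*(X^P;\F)^{N_GP},
\end{equation}
compatibly with products.

For a subgroup $K\le G$, write $\hat K=\Hom(K,\{\pm1\})$, regarded as an $\F$-vector space. We use the following result of Holler and Kriz \cite{HK}; see also \cite{HS}. If $E$ is an elementary abelian $2$-group of rank $r$, then the $\F$-algebra $\pi_*\Phi^EH\uF$ is generated by its elements of degree $1$, and its Poincar\'e series is
\begin{equation}\label{eqn:HK}
 p_r(t)=\prod_{i=0}^{r-1}\frac{1+(2^i-1)t}{1-t}.
\end{equation}

\begin{proposition}\label{prop:homotopy}
For every $K\le G$, the algebra $\pi_*\Phi^KH\uN$ is generated in degree $1$ and has Poincar\'e series $p_r(t)$, where $r=\dim\hat K$.
\end{proposition}

\begin{proof}
This algebra is the reduced $K$-equivariant homology, with coefficients in $\uN$, of the based $K$-space $\tE_K$ whose $K$-fixed set is $S^0$ and which is contractible as an $L$-space for each proper subgroup $L$. Apply (\ref{eqn:chains}) for the group $K$. By the transfer, the summand indexed by $P$ is a retract of $\tilde C_*(\tE_K^P;\F)^{L_P}$, which is acyclic unless $L_P=K$. So only $P=O^2(K)$ contributes.

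For this $P$, the quotient $Q=K/P$ is a $2$-group and $\tE_K^P$ is a model for $\tE_Q$. Let $E$ be the Frattini quotient of $Q$, which is elementary abelian of rank $r$. A subgroup of $Q$ is proper if and only if its image in $E$ is proper, so $\tE_E$ is another model for $\tE_Q$. Our algebra is therefore the homology of $\tilde C_*(\tE_E;\F)^E$, which is $\pi_*\Phi^EH\uF$.
\end{proof}

Let
\[
 D=mO_1=\Sigma B_GO(1)^{-\omega}
\]
be the first stage of the rank filtration (\ref{eqn:rank}) of $mO$. The spectrum $D^{\smsh n}$ is connective and its $\upi_0$ is generated by the unit, so it has at most one unit-preserving map to $H\uN$. One such map is
\begin{equation}\label{eqn:mun}
 \mu_n\colon D^{\smsh n}\to mO^{\smsh n}\to mO\xrightarrow{\mu}H\uN.
\end{equation}
By uniqueness, $\mu_n$ is the $n$-fold product of $\mu_1$ and is invariant under permutations of the factors.

\begin{proposition}\label{prop:generation}
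Let $K\le G$ and $r=\dim\hat K$. The Poincar\'e series of $H_*(\Phi^KH\uN)$ is
\[
 p_r(t)\prod_{i\ge1}\frac1{1-t^{2^i-1}},
\]
and $\mu_n$ induces a surjection $H_i(\Phi^KD^{\smsh n})\to H_i(\Phi^KH\uN)$ for $i\le n$.
\end{proposition}

\begin{proof}
Write $R=\Phi^KH\uN$. The inflation $\infl H\F$ is connective with $\upi_0=\uA/2$. So there is a unique unit-preserving map $\infl H\F\to H\uN$, and it is a ring map. It induces a ring map $H\F\to R$. Multiplying this map with a basis of $\pi_*R$ expresses $R$ as a wedge of suspensions of $H\F$. Hence we have an isomorphism of algebras
\[
 \mathcal A_*\otimes\pi_*R\iso H_*R,
\]
where $\mathcal A_*=\F[\xi_1,\xi_2,\dots]$ is the dual Steenrod algebra, $|\xi_i|=2^i-1$, and $\pi_*R$ is included by the Hurewicz map. This gives the Poincar\'e series.

We claim that the image of $H_*(\Phi^KD)$ generates $H_*R$ as an algebra. The map $\mu_1$ is an isomorphism on $\upi_0$ and $\upi_1H\uN=0$, so its cofiber is $1$-connected. The same is then true after applying $\Phi^K$, so $\pi_1\Phi^KD\to\pi_1R$ is onto. By Proposition~\ref{prop:homotopy}, this accounts for the generators of $\pi_*R$.

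Next let $D_0=\Sigma(\R P^\infty)^{-\omega}$ be the nonequivariant version of $D$. Classifying the tautological line bundle with trivial $G$-action gives a map $\infl D_0\to D$. By uniqueness of unit-preserving maps, its composite with $\mu_1$ factors through the inflation of the Thom class $D_0\to H\F$. So the image of $H_*(\Phi^KD)$ contains that of $H_*D_0\to\mathcal A_*$. Up to suspension, $H^*D_0=x^{-1}\F[x]$, and the Milnor primitives satisfy
\[
 Q_i(x^{-1})=x^{2^{i+1}-2}\ne0 .
\]
Therefore the image contains each $\xi_{i+1}$ modulo decomposables. This proves the claim.

The algebra $H_*R$ is connected, so an element of degree at most $n$ is a sum of products of at most $n$ of these generators. Since $1$ also lies in the image of $H_*(\Phi^KD)$, the K\"unneth theorem completes the proof.
\end{proof}

\section{A summand of a Thom spectrum}\label{sec:summand}

The spectrum $D^{\smsh n}$ is much larger than $H\uN$. To cut it down, we replace it by a spectrum with more symmetry.

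Fix $n\ge1$. Let $\Lambda=\F^n$, with standard basis $\epsilon_1,\dots,\epsilon_n$, let $V=\Hom(\Lambda,\{\pm1\})$, and let $\Gamma=GL(\Lambda)$. Let $E$ be the universal $G\times(V\rtimes\Gamma)$-space for the family of subgroups that meet $V$ trivially. Then $B=E/V$ is a model for $B_GV$ on which $\Gamma$ acts by $G$-maps. Each $\lambda\in\Lambda$ is a character of $V$, so defines a real $G$-line bundle $L_\lambda$ over $B$. The sum
\[
 \rho=\bigoplus_{0\ne\lambda\in\Lambda}L_\lambda
\]
is a $G\times\Gamma$-vector bundle, with $g\in\Gamma$ carrying $L_\lambda$ to $L_{g\lambda}$.

\begin{definition}
Let $X_n$ be the $2$-localization of the $G$-spectrum $\Sigma^nB^{-\rho}$, with its action of $\Gamma$. For an ordered basis $\lambda_1,\dots,\lambda_n$ of $\Lambda$, let
\[
 \sym{\lambda_1,\dots,\lambda_n}\in[X_n,H\uN]^G=H_G^{\rho-n}(B_+;\uN)
\]
be the class of the composite
\begin{equation}\label{eqn:symbol}
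 \Sigma^nB^{-\rho}\xrightarrow{\ j\ }\Sigma^nB^{-(L_{\lambda_1}\oplus\dots\oplus L_{\lambda_n})}\simeq D^{\smsh n}\xrightarrow{\mu_n}H\uN.
\end{equation}
Here $j$ is induced by the zero section of the sum of the remaining line bundles, and the equivalence comes from the $G$-equivalence $B\to B_GO(1)^n$ classifying the $L_{\lambda_i}$. We write $u=\sym{\epsilon_1,\dots,\epsilon_n}$.
\end{definition}

We let $\Gamma$ act on cohomology groups on the left, by $g\cdot y=(g^{-1})^*y$. Naturality of Thom spectra then gives
\[
 g\cdot\sym{\lambda_1,\dots,\lambda_n}=\sym{g\lambda_1,\dots,g\lambda_n}.
\]

For $K\le G$, the components of $B^K$ are indexed by $\Hom(K,V)=\Hom(\Lambda,\hat K)$, and the inclusion of each into $B\simeq BV$ is a nonequivariant equivalence. Over the component indexed by $f\colon\Lambda\to\hat K$, the group $K$ acts on the fibers of $L_\lambda$ by the character $f(\lambda)$. So the fixed subbundle of $\rho$ is the sum of the $L_\lambda$ with $0\ne\lambda\in\ker f$. Identify $H^*BV$ with $\Sym\Lambda$ by $\lambda=w_1(L_\lambda)$. The Thom isomorphism gives
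\begin{equation}\label{eqn:fixedX}
 H^*(\Phi^KX_n)\iso\bigoplus_{f\colon\Lambda\to\hat K}\Sigma^{\,n+1-|\ker f|}\Sym\Lambda .
\end{equation}
Because mod $2$ Thom classes are unique, $g\in\Gamma$ carries the summand indexed by $f$ to the one indexed by $fg^{-1}$, by its usual action on $\Sym\Lambda$.

\begin{proposition}\label{prop:onto}
For every $K\le G$ and $i\le n$, the map $u_*\colon H_i(\Phi^KX_n)\to H_i(\Phi^KH\uN)$ is onto.
\end{proposition}

\begin{proof}
On the summand indexed by $f$, the map $(\Phi^Kj)^*$ is multiplication by an Euler class, namely the product of the nonzero elements of $\ker f$ other than the $\epsilon_i$. This is injective, because $\Sym\Lambda$ is a domain. So $\Phi^Kj$ is onto in homology, and Proposition~\ref{prop:generation} applies.
\end{proof}

The key point is that the classes (\ref{eqn:symbol}) satisfy the relations that define the Steinberg module. The second of these is a version, for line bundles, of a relation among characters found in \cite{HK,HS}.

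\begin{proposition}\label{prop:relations}
The class $\sym{\lambda_1,\dots,\lambda_n}$ does not depend on the order of the basis. For every basis $\alpha,\beta,\lambda_3,\dots,\lambda_n$, we have
\[
 \sym{\alpha,\beta,\lambda_3,\dots,\lambda_n}+\sym{\alpha,\alpha+\beta,\lambda_3,\dots,\lambda_n}+\sym{\beta,\alpha+\beta,\lambda_3,\dots,\lambda_n}=0.
\]
\end{proposition}

\begin{proof}
Reordering the basis changes the map to $D^{\smsh n}$ by a permutation of the factors and a permutation of the $n$ suspension coordinates. The first does not affect $\mu_n$. The second contributes a sign, and $2=0$ in $\uN$.

The three classes in the relation all factor through the map
\[
 \Sigma^nB^{-\rho}\to\Sigma^nB^{-(L_\alpha\oplus L_\beta\oplus L_{\alpha+\beta}\oplus L_{\lambda_3}\oplus\dots\oplus L_{\lambda_n})},
\]
whose target is $2$-locally $X_2\smsh D^{\smsh(n-2)}$. There they are the products of $\mu_{n-2}$ with the corresponding three classes on $X_2$. So we may assume that $n=2$.

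Let $c\in GL_2(\F)$ have order $3$, and let $X'$ be the summand of $X_2$ split off by the idempotent $\theta=(1+c+c^2)/3$. The element $c$ permutes the three unordered bases of $\Lambda$ cyclically. Hence the sum in question is $3\theta\cdot\sym{\alpha,\beta}$, which lies in $[X',H\uN]^G$. We show that this group is $0$.

In (\ref{eqn:fixedX}), the summands with $f\ne0$ lie in degrees at least $1$. The summand with $f=0$ is $\F$ in degree $-1$ and $\Lambda$ in degree $0$, and $\theta\Lambda=0$. So, for every $K$, the only nonzero group $H_i(\Phi^KX')$ with $i\le0$ is $H_{-1}=\F$. A point of the component of $B^G$ indexed by $f=0$ gives a $G$-map
\[
 S^{-1}_{(2)}\to X_2\to X'
\]
that hits this class for every $K$. By Lemma~\ref{lem:connectivity}, its cofiber $C$ is $0$-connected, so $[C,H\uN]^G=0$. Since $[S^{-1}_{(2)},H\uN]^G=0$ as well, we get $[X',H\uN]^G=0$.
\end{proof}

Let $\mathbf e\in\Z_{(2)}[\Gamma]$ be the Steinberg idempotent (\ref{eqn:idempotent}) and let $\St_n=\F[\Gamma]\mathbf e$. If $\mathbf e=\sum a_gg$, then $\sum a_gg^{-1}$ is an idempotent self-map of $X_n$ in the homotopy category, inducing the action of $\mathbf e$ on cohomology.

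\begin{definition}
Let $Y_n$ be the summand of $X_n$ split off by this idempotent, and let $v_n\colon Y_n\to H\uN$ be the restriction of $u$.
\end{definition}

\begin{corollary}\label{cor:onto}
The map $v_n$ factors through $\mu\colon mO\to H\uN$. For every $K\le G$ and $i\le n$, it induces a surjection $H_i(\Phi^KY_n)\to H_i(\Phi^KH\uN)$.
\end{corollary}

\begin{proof}
The first statement follows from (\ref{eqn:mun}), because $mO$ is $2$-local. By Proposition~\ref{prop:relations} and Lemma~\ref{lem:presentation}, there is a $\Gamma$-linear map $\St_n\to[X_n,H\uN]^G$ taking $\mathbf e$ to $u$. Since $\mathbf e\cdot\mathbf e=\mathbf e$, we get $\mathbf e\cdot u=u$. This says that $u$ is the composite of the projection $X_n\to Y_n$ with $v_n$, so the second statement follows from Proposition~\ref{prop:onto}.
\end{proof}

\section{The size of the summand}\label{sec:size}

Write $\binom rd_2$ for the number of $d$-dimensional subspaces of $\F^r$.

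\begin{proposition}\label{prop:size}
Let $K\le G$ and $r=\dim\hat K$. The Poincar\'e series of $H^*(\Phi^KY_n)$ is
\[
 \sum_{d=0}^{\min(r,n)}\binom rd_2\,2^{\binom d2}\Big(\frac t{1-t}\Big)^d\ \prod_{i=1}^{n-d}\frac1{1-t^{2^i-1}}.
\]
\end{proposition}

\begin{proof}
We have
\[
 H^*(\Phi^KY_n)=\mathbf e\,H^*(\Phi^KX_n)\iso\Hom_\Gamma\big(\St_n,H^*(\Phi^KX_n)\big).
\]
Two linear maps $\Lambda\to\hat K$ lie in the same $\Gamma$-orbit if and only if they have the same image. So, for $d\le\min(r,n)$, there are $\binom rd_2$ orbits of maps of rank $d$.

Consider one of these, and put $m=n-d$. Write $\Lambda=\Lambda'\oplus\Lambda''$, where $\Lambda'$ is spanned by the first $m$ basis vectors and $\Lambda''$ by the last $d$. The orbit contains a map with kernel $\Lambda'$. Its stabilizer is the group $Q$ of automorphisms that preserve $\Lambda'$ and act trivially on $\Lambda/\Lambda'$. By (\ref{eqn:fixedX}) and Frobenius reciprocity, the orbit contributes
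\[
 \Sigma^{\,n+1-2^m}\Hom_Q(\St_n,\Sym\Lambda).
\]
By Lemma~\ref{lem:restriction}, this is the sum of $2^{\binom d2}$ copies of
\[
 \Sigma^{\,n+1-2^m}\Hom_{GL(\Lambda')}(\St_m,\Sym\Lambda')\otimes\Sym\Lambda''.
\]
By (\ref{eqn:MP}), the Poincar\'e series of each copy is
\[
 t^{\,n+1-2^m}\cdot\frac{t^{\,2^m-1-m}}{\prod_{i=1}^m(1-t^{2^i-1})}\cdot\frac1{(1-t)^d}
 =\Big(\frac t{1-t}\Big)^d\prod_{i=1}^{m}\frac1{1-t^{2^i-1}}.
\]
Summing over the orbits gives the result.
\end{proof}

\begin{corollary}\label{cor:bound}
For all $K\le G$ and all $i$, we have $\dim H_i(\Phi^KY_n)\le\dim H_i(\Phi^KH\uN)$.
\end{corollary}

\begin{proof}
Extending the products in Proposition~\ref{prop:size} to all $i\ge1$, and the sum to all $d\le r$, can only increase the coefficients. The $q$-binomial theorem says that
\[
 \sum_{d=0}^r\binom rd_2\,2^{\binom d2}z^d=\prod_{i=0}^{r-1}(1+2^iz),
\]
and for $z=t/(1-t)$ the right side is $p_r(t)$. So the enlarged series is the one in Proposition~\ref{prop:generation}.
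\end{proof}

\section{The splitting of $mO$}\label{sec:splitting}

We can now prove the first statement of Theorem~\ref{thm:B}, together with the consequence that we need for characteristic numbers.

\begin{theorem}\label{thm:splitting}
There is a map of $G$-spectra $s\colon H\uN\to mO$ with $\mu s\simeq\mathrm{id}$. The Hurewicz map $h\colon mO\to H\uN\smsh mO$ has a left inverse.
\end{theorem}

\begin{proof}
By Corollaries~\ref{cor:onto} and~\ref{cor:bound}, the map $v_n\colon Y_n\to H\uN$ induces an isomorphism on $H_i\Phi^K$ for all $K$ and all $i\le n$. By Lemma~\ref{lem:connectivity}, its cofiber is $n$-connected.

The $G$-spectrum $H\uN$ is connective with finite homotopy groups, so it has a $G$-CW structure with finite skeleta $Z_n$. Every map from $Z_n$ to an $n$-connected $G$-spectrum is null. Hence the inclusion $Z_n\to H\uN$ lifts to $Y_n$, and so to $mO$. The set $\mathcal L_n\subset[Z_n,mO]^G$ of such lifts is therefore nonempty. It is finite, because $Z_n$ is finite and the homotopy groups of $mO$ are finite. So $\lim_n\mathcal L_n$ is nonempty.

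By the Milnor exact sequence, an element of this limit comes from a map $s\colon H\uN\to mO$. The composite $\mu s$ induces the identity on $\upi_0$, so it is homotopic to the identity.

Since $\mu$ is an isomorphism on $\upi_0$, the map $s$ preserves the unit. Therefore
\[
 \kappa\colon H\uN\smsh mO\xrightarrow{s\smsh1}mO\smsh mO\to mO
\]
satisfies $\kappa h\simeq\mathrm{id}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:splitting} and (\ref{eqn:chains}), both maps in
\[
 \fN_n^G(X)\iso\pi_n^G(mO\smsh X_+)\to H_n^G(X_+;\uN)\to H_n^G(X_+;\uF)
\]
are naturally split surjective. It remains to see that the composite takes $[M,f]$ to $f_*[M]$, where $[M]$ is the sum of the top simplices of an equivariant triangulation. By naturality we may take $f$ to be the identity. Since $M$ has no cells above dimension $n$, the forgetful map $H_n^G(M_+;\uF)\to H_n(M)$ is injective. So the claim follows from the nonequivariant one.
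\end{proof}

\begin{remark}
The construction of $\kappa$ applies to every $mO$-module spectrum $R$, for example to tom Dieck's homotopical bordism spectrum $MO$. So $R\to H\uN\smsh R$ has a left inverse, and the Hurewicz map for $R$-homology is split injective in all $RO(G)$-gradings.
\end{remark}

\section{Characteristic numbers of unoriented manifolds}\label{sec:unoriented}

Let $X$ be a $G$-CW complex, $M$ a closed smooth $G$-manifold of dimension $n$, and $f\colon M\to X$ a $G$-map. Write $B_X=B_GO(n+1)\times X$.

\begin{definition}
For $c\in H_G^{\omega-1}((B_X)_+;\uT)$, the associated \emph{characteristic number} of $(M,f)$ is
\[
 c[M,f]=\sym{(\tau_M,f)^*c,[M]}\in\uT(G/G).
\]
\end{definition}

Theorem~\ref{thm:A} is the case of the following in which $X$ is a point.

\begin{theorem}\label{thm:numbers}
The following are equivalent.
\begin{enumerate}
\item $[M,f]=0$ in $\fN_n^G(X)$.
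\item $(\tau_M,f)_*[M]=0$ in $H^G_{\omega-1}((B_X)_+;\uA)$.
\item $c[M,f]=0$ for every $c\in H_G^{\omega-1}((B_X)_+;\uN^*)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\Sigma^{n+1}B_X^{-\omega}=mO_{n+1}\smsh X_+$, and the cofiber of its map to $mO\smsh X_+$ is $(n+1)$-connected, by (\ref{eqn:rank}). So (\ref{eqn:grading}) gives
\begin{align*}
 H^G_{\omega-1}((B_X)_+;\uT)&\iso\pi_n^G(H\uT\smsh mO\smsh X_+),\\
 H_G^{\omega-1}((B_X)_+;\uT)&\iso[mO\smsh X_+,\Sigma^nH\uT]^G.
\end{align*}
Let $x\colon S^n\to mO\smsh X_+$ be the Pontryagin--Thom class of $(M,f)$. Under these isomorphisms, $(\tau_M,f)_*[M]$ is the Hurewicz image of $x$, and $c[M,f]=x^*c$. Thus (1) implies (2). Also (2) implies (3), because $c[M,f]=\sym{c,(\tau_M,f)_*[M]}$.

Suppose that (1) fails. Then $x\ne0$ by (\ref{eqn:PT}), so $h(x)\in\pi_n^G(H\uN\smsh mO\smsh X_+)$ is nonzero by Theorem~\ref{thm:splitting}. The functor
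\[
 Z\mapsto\Hom\big(\pi_0^G(H\uN\smsh Z),\F\big)
\]
on $G$-spectra is exact and takes wedges to products, so it is representable. Evaluating on the spectra $\Sigma^iG/K_+$ shows that the representing object is $H\uN^*$. A linear functional that is nonzero on $h(x)$ is therefore a class $c\in[mO\smsh X_+,\Sigma^nH\uN^*]^G$. The element $x^*c\in\Hom(\uN(G/G),\F)$ takes $1$ to $c(h(x))\ne0$, so (3) fails.
\end{proof}

The splitting also tells us which systems of characteristic numbers occur.

\begin{corollary}
The Hurewicz map identifies $\fN_n^G(X)$ with the equalizer of the two maps
\[
 d^0,d^1\colon\pi_n^G(H\uN\smsh mO\smsh X_+)\to\pi_n^G(H\uN\smsh H\uN\smsh mO\smsh X_+)
\]
that insert the unit as the first and as the second factor.
\end{corollary}

\begin{proof}
The map $h$ is injective and $d^0h=d^1h$. If $d^0y=d^1y$, then applying $1\smsh\kappa$ gives $h(\kappa y)=y$.
\end{proof}

Here is a sample application, generalizing the fact that stably parallelizable manifolds of positive dimension bound mod $2$.

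\begin{corollary}
Let $M$ be a closed smooth $G$-manifold of dimension $n>0$, with $TM\oplus\R^k\iso M\times(W\oplus\R^k)$ for a representation $W$. If $W^G\ne0$, or if $G$ is a $2$-group, then $M$ bounds equivariantly.
\end{corollary}

\begin{proof}
The Pontryagin--Thom class factors as $S^n\to S^{n-W}\to mO$. So its image under $h$ comes from $\pi_n^G(H\uN\smsh S^{n-W})=[S^W,H\uN]^G$. If $W^G\ne0$, this group vanishes because $S^W$ is $0$-connected. If $G$ is a $2$-group, it is $\tilde H^0(S^W/G)=0$.
\end{proof}

\begin{remark}
Let $G$ be a cyclic $2$-group acting faithfully on a plane $W$ by rotations. Each $S^W/K$ is a $2$-sphere, from which we get $H\uN^*\simeq\Sigma^{2-W}H\uF$. So, for these groups, Theorem~\ref{thm:A} can be stated using classes with constant coefficients in grading $\omega+1-W$. The numbers then lie in the $RO(G)$-graded cohomology of a point, as they do in \cite{CH}.
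\end{remark}

\begin{remark}\label{rem:C4}
Theorem~\ref{thm:A} cannot be obtained by applying Thom's theorem to the fixed sets. Let $\sigma$ be the sign representation of $C_2$ and let
\[
 M=C_4\times_{C_2}\mathbb P(\R\oplus3\sigma).
\]
Then $M^{C_4}$ is empty, and $M$ bounds as a $C_2$-manifold, being two copies of the same one. So every fixed set bounds, together with its normal bundle. Suppose that $M=\partial W$ as a $C_4$-manifold. The two isolated points of $M^{C_2}$ are then the ends of an arc in $W^{C_2}$. A generator of $C_4$ reverses this arc, so fixes one of its points. It acts on the $3$-dimensional normal space there with square $-1$, which is impossible.
\end{remark}

\section{Characteristic numbers of complex manifolds}\label{sec:complex}

In this section $\omega$ is the tautological bundle over $B_GU(n)$. For a closed complex $G$-manifold $M$ of complex dimension $n$, the map $\tau_M\colon M\to B_GU(n)$ classifies the tangent bundle. As in \cite{CH}, the characteristic numbers of $M$ are the elements $c[M]=\sym{\tau_M^*c,[M]}$ of the cohomology of a point, for $c\in H_G^{\omega+RO(G)}(B_GU(n)_+;\uA)$.

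\subsection{Abelian groups}

The geometric unitary bordism ring $\Omega^{U,G}_*$ of a finite abelian group is torsion free \cite{Ossa}. So the first part of Theorem~\ref{thm:C} follows from the next result.

\begin{proposition}
Let $G$ be any finite group. If $c[M]=c[M']$ for all $c\in H_G^\omega(B_GU(n)_+;\uA)$, then $[M]-[M']$ has finite order in $\Omega^{U,G}_{2n}$.
\end{proposition}

\begin{proof}
Let $T=B_GU(n)^{-\omega}$, and let $x\in\pi_0^GT$ be the difference of the two Pontryagin--Thom classes. Suppose that $x$ has infinite order. Rational $G$-spectra are equivalent to graded rational Mackey functors, and these form a semisimple category \cite[Appendix~A]{GM}. So the image of $x\colon\uA\otimes\Q\to\upi_0T\otimes\Q$ is a nonzero summand of both source and target. This gives a map $T\to H(\uA\otimes\Q)$ that is nonzero on $x$. Since $T$ is bounded below and of finite type, a nonzero multiple of this map lifts to $H\uA$, contradicting the hypothesis.

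Hence $x$ is torsion. Applying $\Phi^K$, we see that $M^K$ and $(M')^K$ have the same class in $H_*(B_GU(n)^K;\Q)$, for every $K$. That is, the fixed sets, with the isotypical parts of their normal bundles, have the same Chern numbers. By the method of families of Conner and Floyd, these fixed point data determine a class in $\Omega_*^{U,G}\otimes\Q$; see \cite{ASSU}.
\end{proof}

\subsection{Unramified classes}

Samperton \cite{Sam} used the Bogomolov multiplier to find free actions on surfaces that do not bound; see also \cite{ASSU}. We need an obstruction of this kind in all dimensions. The argument is modeled on the extension of unramified Brauer classes to a resolution of a quotient variety \cite{Bog}.

Let $W$ be a $G$-space, with Borel construction $W_{hG}$. Suppose that $g,h\in G$ commute and that $\gamma$ is a path in $W^g$ with $\gamma(1)=h\gamma(0)$. Then $\gamma$ extends to a map $\R\to W$ that is equivariant along $(g,h)\colon\Z^2\to G$, where the first factor acts trivially on $\R$ and the second by translation. On Borel constructions we get a map from a torus, hence a class
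\[
 [g,h,\gamma]\in H_2(W_{hG};\Z).
\]
This class is natural in the pair $(G,W)$. It has finite order, because the map factors through $B\sym g\times S^1$.

\begin{definition}
A class $\beta\in H^2(W_{hG};\Z/3)$ is \emph{unramified} if it vanishes on every $[g,h,\gamma]$.
\end{definition}

\begin{proposition}\label{prop:unramified}
Let $G$ be a $3$-group and $W$ a compact oriented $G$-manifold, with free action on $\partial W$. If $\beta\in H^2(W_{hG};\Z/3)$ is unramified, then the map $\partial W/G\to K(\Z/3,2)$ defined by $\beta$ represents $0$ in oriented bordism.
\end{proposition}

\begin{proof}
We use induction on $|G|$, the case of the trivial group being clear. Let $z$ be a central element of order $3$, let $Z=\sym z$, and let $\bar G=G/Z$. Components of $W$ that are fixed pointwise by $z$ are closed, and we discard them.

The normal bundle of $W^z$ has a unique complex structure in which $z$ acts as $e^{2\pi i/3}$, and $G$ preserves this structure. Using an invariant tubular neighborhood, form the complex blow-up of $W$ along $W^z$. It is an oriented $G$-manifold with the same boundary, and the pullback of $\beta$ to it is unramified. So we may assume that $F=W^z$ has codimension $2$, with complex normal line bundle $\nu$. Then $\bar W=W/Z$ is a smooth oriented $\bar G$-manifold, containing $F$ with normal bundle $\nu^{\otimes3}$. The action on $\partial\bar W$ is free, with quotient $\partial W/G$. The map $q\colon W_{hG}\to\bar W_{h\bar G}$ is an equivalence over the complement of $F$. It suffices to show that the restriction of $\beta$ to this complement extends to an unramified class $\bar\beta$ on $\bar W_{h\bar G}$.

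We first show that it extends. By the Gysin sequence, the obstruction lies in $H^1(F_{h\bar G};\Z/3)$. Its value on a loop is the value of $\beta$ on the torus lying over that loop in the normal circle bundle. A loop is given by an element $h\in G$ and a path $\gamma$ in $F$ with $\gamma(1)=h\gamma(0)$. Lift it to a map $\tilde\gamma\colon\R\to S(\nu)$ with $\tilde\gamma(b+1)=h\tilde\gamma(b)$. The torus is then induced by the map
\[
 \R^2\to S(\nu),\qquad(a,b)\mapsto e^{2\pi ia/3}\,\tilde\gamma(b),
\]
which is equivariant along $(z,h)\colon\Z^2\to G$. Shrinking the fibers of $\nu$ shows that its class in $W_{hG}$ is $[z,h,\gamma]$. So the obstruction vanishes, and we choose an extension $\bar\beta$.

The difference $q^*\bar\beta-\beta$ vanishes off $F$, so it is a combination of Thom classes of components of $F_{hG}$. It is therefore the reduction of an integral class, and vanishes on homology classes of finite order. Hence $q^*\bar\beta$ is unramified. To finish, we show that every class $[\bar g,\bar h,\bar\gamma]$ for $\bar W$ is the image of a class $[g,h,\gamma]$ for $W$. Let $C$ be the component of $\bar W^{\bar g}$ containing $\bar\gamma$. At a point of $C\cap F$, the element $\bar g$ acts on the normal line of $F$ by a complex scalar. So either $C\subset F$, or $C\cap F$ has codimension $2$ in $C$.

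Suppose that $C\subset F$. Take $\gamma=\bar\gamma$ and any lifts $g$ and $h$. The element $g$ acts on $\nu$ along $\gamma$ by a constant root of unity. So $g$ and $hgh^{-1}\in gZ$ act by the same scalar at $\gamma(1)$. Since $Z$ acts faithfully on $\nu$, we get $hgh^{-1}=g$.

In the other case, we can deform $\bar\gamma$ within $C$ so that it misses $F$, keeping $\bar\gamma(1)=\bar h\bar\gamma(0)$. Lift it to a path $\gamma$ in the covering space $W\setminus F$. Let $g$ and $h$ be the unique lifts with $g\gamma(0)=\gamma(0)$ and $h\gamma(0)=\gamma(1)$. Then $g$ fixes all of $\gamma$. Both $g$ and $hgh^{-1}$ are lifts of $\bar g$ fixing $\gamma(1)$, so again they are equal.
\end{proof}

\subsection{Two varieties with the same numbers}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:C}]
Since $B_0(G)$ is a nontrivial finite $3$-group, there are classes $\beta\in H^2(G;\Z/3)$ and $x\in H_2(G;\Z)$ such that $\beta$ vanishes on all tori and $\beta(x)=1$. Choose $s$ with $3^sx=0$. Represent $x$ by a map $\phi\colon C\to BG$ from a connected compact Riemann surface, and let $\tilde C\to C$ be the corresponding $G$-covering. Let $J\subset\mathbb CP^9$ be a smooth cubic hypersurface, with trivial action. Put
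\[
 M=\tilde C\times J^s\qquad\text{and}\qquad M'=G\times C\times J^s,
\]
both of complex dimension $n=8s+1$.

We first compare characteristic numbers. The actions are free, so $\tau_M$ and $\tau_{M'}$ factor through $EG\times BU(n)$, where $G$ acts trivially on $BU(n)$. We have
\[
 H^G_\omega((EG\times BU(n))_+;\uA)\iso H_{2n}(BG\times BU(n);\Z),
\]
and the images of $[M]$ and $[M']$ correspond to the images of the fundamental classes of the quotients. The classes $(\phi,\tau_C)_*[C]$ and $(*,\tau_C)_*[C]$ in $H_2(BG\times BU(1);\Z)$ differ by $x\times1$. So the difference of the images of $[M]$ and $[M']$ is obtained by Whitney sum from
\[
 x\times1\times(\tau_J)_*[J]\times\dots\times(\tau_J)_*[J].
\]
The Chern classes of $J$ are multiples of powers of the hyperplane class, so all its Chern numbers are divisible by $3$. Hence $(\tau_J)_*[J]$ is divisible by $3$, and the displayed class is $0$. Thus $(\tau_M)_*[M]=(\tau_{M'})_*[M']$, and all characteristic numbers of $M$ and $M'$ agree, in every grading and with any coefficients.

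Now suppose that $W$ is an oriented $G$-bordism between $M$ and $M'$. The pullback of $\beta$ to $W_{hG}$ is unramified. Proposition~\ref{prop:unramified} gives
\begin{equation}\label{eqn:annihilate}
 [J]^s\cdot\iota=0\quad\text{in }MSO_*(K(\Z/3,2)),
\end{equation}
where $\iota$ generates the reduced bordism group $\Z/3$ in dimension $2$.

In proving the Conner--Floyd conjecture, Ravenel and Wilson \cite{RW} showed that, for an odd prime $p$, the annihilator of the fundamental class in $BP_k(K(\Z/p,k))$ is the ideal $(p,v_1,\dots,v_{k-1})$. At the prime $3$, oriented bordism is obtained from $BP$-homology by a free extension of scalars to $\Z_{(3)}[y_4,y_8,\dots]$, where $|y_i|=i$. Since $|v_1|=4$, the annihilator of $\iota$ is contained in $(3,y_4)$. The Milnor number of $J$, given by the sum of the eighth powers of its Chern roots, is $3(10-3^8)$. This is not divisible by $9$, so $[J]$ may be taken as $y_{16}$ (see \cite{Stong68}). Hence $[J]^s\notin(3,y_4)$, contradicting (\ref{eqn:annihilate}).
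\end{proof}

\appendix

\section{Equivariant ordinary cohomology and bordism}\label{app:background}

We work in the homotopy category of genuine $G$-spectra, in which idempotents split. A $G$-spectrum $Z$ is \emph{$k$-connected} if $\pi_i^KZ=0$ for all $i\le k$ and all $K\le G$, and \emph{connective} if it is $(-1)$-connected. If $Z$ is connective, then $[Z,H\uT]^G=\Hom(\upi_0Z,\uT)$.

The geometric fixed point functor $\Phi^K$ preserves smash products and homotopy colimits. It satisfies $\Phi^K\infl Z\simeq Z$ for a nonequivariant spectrum $Z$, and $\Phi^K(B^\xi)\simeq(B^K)^{\xi^K}$ for the Thom spectrum of a virtual $G$-bundle $\xi$. Induction on the subgroup, using the isotropy separation sequence, shows that $Z$ is $k$-connected if and only if every $\Phi^KZ$ is $k$-connected. Combining this with the Hurewicz theorem and Nakayama's lemma gives the following.

\begin{lemma}\label{lem:connectivity}
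Let $C$ be a $2$-local $G$-spectrum such that each $\Phi^KC$ is bounded below and has finitely generated $\Z_{(2)}$-homology groups. If $H_i(\Phi^KC)=0$ for all $K$ and all $i\le k$, then $C$ is $k$-connected.\qed
\end{lemma}

In the theory of \cite{CW}, a $G$-vector bundle $\xi$ over $B$ determines a grading, which we also call $\xi$. For $\alpha\in RO(G)$, the Thom isomorphism \cite[Theorem~3.11.3]{CW} gives
\begin{equation}\label{eqn:grading}
\begin{aligned}
 H_G^{\xi+\alpha}(B_+;\uT)&\iso[B^{-\xi},\Sigma^\alpha H\uT]^G,\\
 H^G_{\xi+\alpha}(B_+;\uT)&\iso\pi_\alpha^G(H\uT\smsh B^{-\xi}).
\end{aligned}
\end{equation}
The fundamental class $[M]\in H^G_{TM}(M_+;\uA)$ of a closed $G$-manifold is the Hurewicz image of the collapse map $S^0\to M^{-TM}$, and evaluation on $[M]$ is composition with that map. We use no other gradings, so the reader may take these statements as definitions.

Let $mO_m=\Sigma^mB_GO(m)^{-\omega}$, so that $mO_0=S^0$. The sphere bundle of $\omega$ over $B_GO(m)$ is a model for $B_GO(m-1)$. This gives cofiber sequences
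\begin{equation}\label{eqn:rank}
 mO_{m-1}\to mO_m\to\Sigma^mB_GO(m)_+,
\end{equation}
and $mO$ is the homotopy colimit of the $mO_m$. Whitney sum makes it a homotopy commutative ring $G$-spectrum; see \cite[\S6.1]{Schwede}. For finite $G$, the Pontryagin--Thom map
\begin{equation}\label{eqn:PT}
 \fN_n^G(X)\to\pi_n^G(mO\smsh X_+)
\end{equation}
is an isomorphism for every $G$-CW complex $X$. This is Wasserman's theorem \cite{Was}; see \cite[Theorem~6.2.33]{Schwede}.

By (\ref{eqn:rank}), $mO$ is connective, the unit $\uA\to\upi_0mO=\uN$ is onto, and $mO_1\to mO$ is an isomorphism on $\upi_0$. The Thom class $\mu\colon mO\to H\uN$ is the zeroth Postnikov section, and is a ring map. The fixed sets of $B_GO(m)$ are finite disjoint unions of classifying spaces of compact Lie groups. So the tom Dieck splitting and (\ref{eqn:rank}) show that each $\pi_i^KmO$ is finitely generated. These groups are killed by $2$, hence are finite.

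\section{The Steinberg module}\label{app:steinberg}

Let $\Gamma=GL_n(\F)$, with subgroups $U_n$ of upper triangular matrices and $\Sigma_n$ of permutation matrices. Steinberg \cite{Steinberg} (see also \cite{MP}) showed that
\begin{equation}\label{eqn:idempotent}
 \mathbf e=\frac1{[\Gamma:U_n]}\sum_{w\in\Sigma_n,\ b\in U_n}\sgn(w)\,wb\in\Z_{(2)}[\Gamma]
\end{equation}
is idempotent and that $\St_n=\F[\Gamma]\mathbf e$ has dimension $|U_n|=2^{\binom n2}$.

Mitchell and Priddy \cite{MP} showed that the Steinberg summand of $\F[x_1,\dots,x_n]$ has a basis indexed by the admissible Steenrod monomials $Sq^I$ of length exactly $n$, in degrees $|I|-n$. Equivalently, $\Hom_\Gamma(\St_n,\Sym\F^n)$ has Poincar\'e series
\begin{equation}\label{eqn:MP}
 \frac{t^{\,2^n-1-n}}{\prod_{i=1}^n(1-t^{2^i-1})}.
\end{equation}

The two remaining facts that we use are also standard. We include their short proofs.

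\begin{lemma}\label{lem:presentation}
Let $S_n$ be the $\F[\Gamma]$-module spanned by the unordered bases of $\F^n$, subject to the relations
\[
 \{\alpha,\beta,\lambda_3,\dots,\lambda_n\}+\{\alpha,\alpha+\beta,\lambda_3,\dots,\lambda_n\}+\{\beta,\alpha+\beta,\lambda_3,\dots,\lambda_n\}=0.
\]
Then $S_n$ is spanned by the $U_n$-translates of the standard basis, and there is an isomorphism $S_n\to\St_n$ taking the standard basis to $\mathbf e$.
\end{lemma}

\begin{proof}
Suppose that a basis contains two vectors $\alpha$ and $\beta$ outside $\F^{n-1}$. Then $\alpha+\beta\in\F^{n-1}$, and the relation expresses the basis as a sum of two bases with fewer vectors outside $\F^{n-1}$. So $S_n$ is spanned by bases consisting of a basis of $\F^{n-1}$ and one more vector. The first claim follows by induction, and gives $\dim S_n\le|U_n|$.

Regard $\St_n$ as a submodule of $\F[\Gamma/U_n]$, the vector space on the complete flags. Then $g\mathbf e$ is the sum of the $n!$ flags obtained by ordering the basis $\{g\epsilon_1,\dots,g\epsilon_n\}$. These sums satisfy the relation. Indeed, take an ordering of one of the three bases, and replace the later of its two vectors from $\{\alpha,\beta,\alpha+\beta\}$ by the missing one. This does not change the flag, and it pairs off all the terms. We get a surjection $S_n\to\St_n$, which is an isomorphism by dimension.
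\end{proof}

\begin{lemma}\label{lem:restriction}
Let $n=m+d$, and let $Q\le\Gamma$ consist of the matrices that preserve $\F^m$ and act trivially on $\F^n/\F^m$. As a $Q$-module, $\St_n$ is the sum of $2^{\binom d2}$ copies of $\Ind_{GL_m(\F)}^Q\St_m$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:presentation}, taking the union of bases defines a map $\St_m\otimes\St_d\to\St_n$. It is $GL_m(\F)$-linear, with trivial action on $\St_d$, so extends to a $Q$-map
\[
 \Ind_{GL_m(\F)}^Q(\St_m\otimes\St_d)\to\St_n .
\]
Since $U_n\subset Q\cdot(U_m\times U_d)$, the image contains the $U_n$-translates of the standard basis, so the map is onto. Both sides have dimension $2^{md+\binom m2+\binom d2}=2^{\binom n2}$.
\end{proof}

\end{document}
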